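\documentclass{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{dfs}{Definition}[section]
\newtheorem{lms}[dfs]{Lemma}
\newtheorem{thms}[dfs]{Theorem}
\newtheorem{props}[dfs]{Proposition}
\newtheorem{cors}[dfs]{Corollary}
\newtheorem{rems}[dfs]{Remark}
\numberwithin{equation}{section}

\newcommand{\WA}{\mathrm{W}(A)}
\newcommand{\CuA}{\mathrm{Cu}(A)}
\newcommand{\QT}{\mathrm{QT}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\LDF}{\mathrm{LDF}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\e}{\epsilon}

\begin{document}

\title[The Blackadar-Handelman density conjecture]{The radius of comparison, stable rank, \\ and the Blackadar-Handelman density conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
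We prove that a unital C$^*$-algebra admitting a quasitrace has finite radius of comparison if and only if it has finite stable rank and its lower semicontinuous dimension functions are dense among all dimension functions. This determines exactly which algebras of finite stable rank satisfy the density conjecture of Blackadar and Handelman. For these algebras we also identify the closure of the lower semicontinuous dimension functions: it is a face, and it is nowhere dense unless it is everything. We then disprove the conjecture for simple C$^*$-algebras, by means of an AH algebra of stable rank one and an AH algebra with a unique trace. Finally, we construct a simple nuclear C$^*$-algebra with exactly one dimension function and infinite radius of comparison, so that the stable rank condition cannot be omitted even in the simple nuclear case.
\end{abstract}

\maketitle

\section{Introduction}

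A dimension function on a unital C$^*$-algebra $A$ is a state on its Cuntz semigroup $\WA$. The lower semicontinuous ones are those which come from quasitraces. They form a convex subset $\LDF(A)$ of the compact convex set $\DF(A)$ of all dimension functions. In 1982 Blackadar and Handelman conjectured that $\DF(A)$ is always a simplex, and that $\LDF(A)$ is always dense in it (\cite{BH}). They verified the second statement, which we call the {\it density conjecture}, for commutative algebras.

Brown, Perera and Toms computed $\WA$ for simple unital finite algebras which are exact and $\mathcal{Z}$-stable, or AH of slow dimension growth, and confirmed both conjectures for them (\cite[Theorems A and B]{BPT}). Much has been added since. Strict comparison by traces is now known to force almost divisibility of the Cuntz semigroup in the simple unital non-elementary case (\cite{Th}). The simplex conjecture was proved for algebras of stable rank one in \cite{APRTsr}, and recently in full by Liu and Zhang (\cite{LZ}) and by Ma (\cite{Ma}).

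The density conjecture has fared differently. It was confirmed for further classes in \cite{T09} and \cite{ABPP}, and De Silva proved it whenever the radius of comparison $\rc(A)$ is finite or $\WA$ is almost unperforated (\cite{DS}). Antoine, Perera, Robert and Thiel obtained a partial confirmation through their study of traces on ultrapowers, and suggested that the conjecture might be false (\cite{APRTu}). Ma has now found a counterexample (\cite[Theorem 6.1]{Ma}). It is $2$-subhomogeneous, and so is far from simple. To our knowledge the conjecture has remained open for simple algebras, which are the setting of \cite{BPT}, and for algebras of stable rank one.

Our first main result shows that De Silva's sufficient condition is also necessary as soon as the stable rank $\sr(A)$ is finite. Simplicity, separability and exactness play no role in it.

\vspace{2mm}
\noindent
{\bf Theorem A.} {\it Let $A$ be a unital C$^*$-algebra with a normalised quasitrace. Then $\rc(A)<\infty$ if and only if $\sr(A)<\infty$ and $\LDF(A)$ is dense in $\DF(A)$.}

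\vspace{2mm}
In finite stable rank one can also say what should replace the conjecture when it fails. Write $\hat{x}$ for the rank function of $x\in\WA$ on the space of normalised quasitraces, and $\|\hat{x}\|$ for its supremum. Call a dimension function $d$ {\it absolutely continuous} if $d(x_j)\to 0$ whenever $\|\hat{x}_j\|\to 0$. Call it {\it singular} if there are $a_j\in A_+$ with $\|\hat{a}_j\|\to 0$ and $d(a_j)=1$ for every $j$.

\vspace{2mm}
\noindent
{\bf Theorem B.} {\it Let $A$ be a unital C$^*$-algebra of finite stable rank with a normalised quasitrace. The closure of $\LDF(A)$ is the set of absolutely continuous dimension functions, and is a face of $\DF(A)$. If $\rc(A)=\infty$, then this face is nowhere dense and $A$ has a singular dimension function.}

\vspace{2mm}
Our third result settles the conjecture for simple algebras. It also shows that neither of the two conditions characterising finite radius of comparison in Theorem A implies the other, even among simple nuclear algebras.

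\vspace{2mm}
\noindent
{\bf Theorem C.} {\it There are simple, separable, unital, nuclear and stably finite C$^*$-algebras $A_1$, $A_2$ and $A_3$ with the following properties:
\begin{enumerate}
\item[(i)] $A_1$ is AH of stable rank one, and $\LDF(A_1)$ is nowhere dense in $\DF(A_1)$;
\item[(ii)] $A_2$ is AH and $\LDF(A_2)$ is a single point, but $A_2$ has a singular dimension function;
\item[(iii)] $\DF(A_3)$ is a single point, but $\rc(A_3)=\sr(A_3)=\infty$.
\end{enumerate}}

\vspace{2mm}
The proofs of Theorems A and B have two ingredients. In Section \ref{sec:small} we show, for an arbitrary $A$, that density forces all elements of sufficiently small rank to lie below one fixed multiple of the unit. In Section \ref{sec:sr} we show that finite stable rank reduces every comparison problem to one about elements of small rank. The model for the second step is the theory of infima in Cuntz semigroups of stable rank one algebras (\cite{APRTsr}). We replace infima by a general position argument, but we do rely on Edwards' condition for quasitraces (\cite{APRTe}). The two ingredients are combined in Section \ref{sec:density}.

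Theorem C is proved in Section \ref{sec:examples}. The algebras $A_1$ and $A_2$ are variants of those of Villadsen (\cite{V1}, \cite{V2}). The algebra $A_3$ is built from a uniform Roe algebra of finite trees, and uses Euler classes in the manner of R{\o}rdam (\cite{R03}).

We also obtain an exact criterion for density, regardless of stable rank, when there are finitely many extreme quasitraces (Corollary \ref{cor:finite}). For algebras with both infinite stable rank and infinitely many extreme quasitraces we have only a necessary condition; see Remark \ref{rem:limits}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries and notation}\label{sec:prelim}

\subsection*{Cuntz equivalence}

Let $A$ be a unital C$^*$-algebra. We write $\M_{l,m}(A)$ for the $l\times m$ matrices over $A$, and $1_m$ for the unit of $\M_m(A)$. For $a,b\in\M_\infty(A)_+$, the relation $a\precsim b$ means that $a$ is a norm limit of elements $r^*br$, and $a\sim b$ means that $a\precsim b\precsim a$. The classes $\cl{a}$ form the ordered semigroup $\WA$ under direct sum. Using $A\otimes\mathcal{K}$ in place of $\M_\infty(A)$ gives $\CuA\supseteq\WA$. Throughout, $u:=\cl{1_A}$.

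\begin{props}[\cite{R92}, \cite{KR}]\label{basics}
Let $a,b\in\M_\infty(A)_+$.
\begin{enumerate}
\item[(i)] $a\precsim b$ if and only if $(a-\e)_+\precsim b$ for all $\e>0$. In that case each $(a-\e)_+$ has the form $r^*br$.
\item[(ii)] If $\|a-b\|<\e$, then $(a-\e)_+\precsim b$.
\item[(iii)] If $a\leq b$, or if $a\in\overline{b\M_\infty(A)b}$, then $a\precsim b$.
\item[(iv)] $a+b\precsim a\oplus b$, with equivalence if $ab=0$.
\item[(v)] $v^*v\sim vv^*$ for every matrix $v$ over $A$.
\end{enumerate}
\end{props}

For a rectangular matrix $v$, put $\cl{v}:=\cl{v^*v}$. For matrices of compatible sizes we have
\[
\cl{vw}\leq\cl{v},\qquad \cl{vw}\leq\cl{w},\qquad \cl{v+w}\leq\cl{v}+\cl{w}.
\]
If $v\in\M_{l,m}(A)$ is left invertible, then $\cl{v}=mu$. If $b\in\M_l(A)_+$ and $v\in\overline{b\M_{l,m}(A)}$, then $\cl{v}\leq\cl{b}$. Note that $1_m\precsim b$ if and only if $r^*br$ is invertible in $\M_m(A)$ for some $r$; this is an open condition on $b$. On projections, $\precsim$ is Murray-von Neumann subequivalence.

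\subsection*{Quasitraces and dimension functions}

The set $\DF(A)$ of additive, order preserving maps $d\colon\WA\to[0,\infty)$ with $d(u)=1$ is convex, and compact for pointwise convergence. We write $d(a)$ for $d(\cl{a})$. Such a map is lower semicontinuous exactly when $d(a)=\sup_{\e>0}d((a-\e)_+)$ for all $a$.

Let $\QT(A)$ be the compact convex set of normalised $2$-quasitraces. {\it We assume from now on that $\QT(A)\neq\emptyset$.} The formula $d_\tau(a)=\lim_k\tau(a^{1/k})$ defines an affine bijection of $\QT(A)$ onto $\LDF(A)$ (\cite{BH}). If $A$ is exact, then quasitraces are traces (\cite{Ha}).

The {\it rank} of $x=\cl{a}$ is the bounded lower semicontinuous affine function $\hat{x}=\hat{a}$ on $\QT(A)$ given by $\tau\mapsto d_\tau(a)$. If $a=\sum_j a_j$ is a norm convergent sum of positive elements of $\M_m(A)$, then Proposition \ref{basics} and lower semicontinuity give
\begin{equation}\label{eq:series}
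\cl{a_j}\leq\cl{a}\quad\text{for all } j,\qquad\text{and}\qquad \hat{a}\leq\sum_j\hat{a}_j.
\end{equation}

We need two results from the literature. A {\it functional} on $\CuA$ is an additive, order preserving map into $[0,\infty]$ which preserves zero and suprema of increasing sequences. Each $d_\tau$ extends to a functional. Conversely, a functional which is finite at $u$ restricts on $\WA$ to a nonnegative multiple of some $d_\tau$ (\cite{ERS}).

\begin{props}[Blackadar-R{\o}rdam, {\cite[Lemma 2.8]{BR}}]\label{prop:BR}
If $x,y\in\WA$ and $d(x)<d(y)$ for every $d\in\DF(A)$, then $kx+u+z\leq ky+z$ for some $k\geq1$ and $z\in\WA$.
\end{props}

\begin{thms}[Edwards' condition, {\cite[Theorem 5.3]{APRTe}}]\label{thm:edwards}
For every functional $\lambda$ on $\CuA$ and all $x,y\in\CuA$,
\[
\sup\{\lambda(z)\mid z\leq x,\ z\leq y\}=\inf\{\lambda_1(x)+\lambda_2(y)\mid\lambda=\lambda_1+\lambda_2\},
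\]
where $z$ ranges over $\CuA$ and $\lambda_1,\lambda_2$ range over functionals.
\end{thms}

The next lemma is a standard separation argument (cf.\ \cite{BR}, \cite{DS}).

\begin{lms}\label{lem:HB}
A dimension function $d$ belongs to $\overline{\LDF(A)}$ if and only if $d(x)\leq d(y)$ whenever $x,y\in\WA$ and $\hat{x}\leq\hat{y}$.
\end{lms}

\begin{proof}
Necessity is clear. If $d\notin\overline{\LDF(A)}$, then the Hahn-Banach theorem gives $x_i\in\WA$ and real numbers $t_i$, finite in number, with
\[
\sum_i t_id(x_i)>0>\sup_\tau\sum_i t_i\hat{x}_i(\tau).
\]
(The separating constant has been absorbed by including $u$ among the $x_i$.) Since ranks are bounded, we may take the $t_i$ to be rational, and then integral. Put $x=\sum_{t_i>0}t_ix_i$ and $y=\sum_{t_i<0}|t_i|x_i$. Then $\hat{x}\leq\hat{y}$ and $d(x)>d(y)$.
\end{proof}

\subsection*{The radius of comparison and stable rank}

The {\it radius of comparison} $\rc(A)$ is the infimum of those $r>0$ such that, for $x,y\in\WA$, the inequality $\hat{x}+r\leq\hat{y}$ implies $x\leq y$. It is $\infty$ if there is no such $r$ (\cite{T06}). The {\it stable rank} $\sr(A)$ is the least $n$ for which the left invertible columns are dense in $\M_{n,1}(A)$, and is $\infty$ if there is none (\cite{Ri}). We recall the proof of a well known fact.

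\begin{lms}\label{lem:leftinv}
If $\sr(A)\leq n$, then for every $m\geq1$ the left invertible matrices are dense in $\M_{m+n-1,m}(A)$. Equivalently, the right invertible matrices are dense in $\M_{m,m+n-1}(A)$.
\end{lms}

\begin{proof}
For $m=1$ this is the definition. Let $m\geq2$ and $\psi\in\M_{m+n-1,m}(A)$. The first column of $\psi$ has at least $n$ entries below the top one, and after a perturbation these form a left invertible column. Row operations then give an invertible $E$ with
\[
E\psi=\begin{pmatrix}1&*\\0&\psi_0\end{pmatrix},\qquad\psi_0\in\M_{m+n-2,m-1}(A).
\]
By induction $\psi_0$ is a limit of left invertible matrices. Hence so are $E\psi$ and $\psi$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Elements of small rank}\label{sec:small}

In this section we find an obstruction to density which applies to every unital C$^*$-algebra.

\begin{dfs}
We say that $A$ has {\it property (SB)} (small elements are bounded) if there are $\delta>0$ and $N\in\mathbb{N}$ such that every $x\in\WA$ with $\|\hat{x}\|\leq\delta$ satisfies $x\leq Nu$.
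\end{dfs}

This property concerns matrices of all sizes. The following lemma shows that its failure can already be seen in $A$.

\begin{lms}\label{lem:compress}
Suppose that $A$ does not have property (SB). Then for every $\delta>0$ and $N\geq1$ there is $a\in A_+$ with $\|\hat{a}\|\leq\delta$ and $N\cl{a}\not\leq(N-1)u$.
\end{lms}

\begin{proof}
Suppose that, for some $\delta$ and $N$, there is no such $a$. Let $x=\cl{b}$ satisfy $\|\hat{x}\|\leq\delta/N$ and $x\leq mu$, where $m\geq N$. We claim that $x\leq(m-1)u$.

Given $\e>0$, write $(b-\e)_+=r^*r$, where the matrix $r$ has $m$ rows $r_1,\ldots,r_m$. Each $r_ir_i^*$ belongs to $A_+$, and $\cl{r_i}\leq\cl{r}\leq x$. Thus $a:=\sum_{i=1}^N r_ir_i^*$ has $\|\hat{a}\|\leq\delta$, and
\[
\cl{(b-\e)_+}\leq\sum_{i=1}^m\cl{r_i}\leq N\cl{a}+(m-N)u\leq(m-1)u.
\]
As $\e$ was arbitrary, the claim follows. Applying it repeatedly, we find that $x\leq(N-1)u$ whenever $\|\hat{x}\|\leq\delta/N$. So $A$ has property (SB), a contradiction.
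\end{proof}

\begin{thms}\label{thm:small}
The following are equivalent:
\begin{enumerate}
\item[(i)] $A$ has property (SB);
\item[(ii)] every dimension function on $A$ is absolutely continuous;
\item[(iii)] $A$ has no singular dimension function.
\end{enumerate}
If these conditions fail, then $\LDF(A)$ is nowhere dense in $\DF(A)$. In particular, they hold whenever $\LDF(A)$ is dense.
\end{thms}

\begin{proof}
Assume (i). If $\|\hat{x}\|\leq\delta/k$, then $kx\leq Nu$, and so $d(x)\leq N/k$ for every $d\in\DF(A)$. This gives (ii). That (ii) implies (iii) is clear.

Now suppose that (i) fails. By Lemma \ref{lem:compress} there are positive contractions $b_N\in A$ with
\[
\|\hat{b}_N\|\leq2^{-N}\qquad\text{and}\qquad N\cl{b_N}\not\leq(N-1)u.
\]
Put $a_j=\sum_{N>j}2^{-N}b_N\in A_+$. Then $\|\hat{a}_j\|\leq2^{-j}$ by (\ref{eq:series}). The sets
\[
K_j:=\{d\in\DF(A)\mid d(a_j)=1\}
\]
are compact and decreasing, and any point of their intersection is singular. It therefore suffices to show that each $K_j$ is nonempty.

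Suppose that $K_j=\emptyset$, and put $x=\cl{a_j}\leq u$. Proposition \ref{prop:BR} gives $k$ and $z$ with $kx+u+z\leq ku+z$. By iteration, $t(kx+u)+z\leq tku+z$ for all $t\geq1$. Choose $t$ with $z\leq(t-1)u$, and put $M=t(k+1)$. Then
\[
Mx\leq t(kx+u)\leq tku+z\leq(M-1)u.
\]
Since $x\leq u$, it follows that $Nx\leq(N-1)u$ for all $N\geq M$. But $\cl{b_N}\leq x$ for $N>j$, and this contradicts the choice of $b_N$. Hence (iii) implies (i).

Finally, let $d_0$ be singular, with witnesses $a_j$. For $d\in\DF(A)$ and $0<t\leq1$, the dimension function $(1-t)d+td_0$ takes a value at least $t$ at every $a_j$. Every element of $\overline{\LDF(A)}$ takes a value at most $\|\hat{a}_j\|$ at $a_j$. Thus $(1-t)d+td_0\notin\overline{\LDF(A)}$. Letting $t\to0$, we see that $\overline{\LDF(A)}$ has empty interior.
\end{proof}

\begin{cors}\label{cor:finite}
Suppose that $\QT(A)$ has finitely many extreme points. Then $\LDF(A)$ is dense in $\DF(A)$ if and only if $A$ has property (SB), and in that case $\LDF(A)=\DF(A)$.
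\end{cors}

\begin{proof}
Density implies (SB) by Theorem \ref{thm:small}. Assume (SB), and let $d\in\DF(A)$ and $a\in\M_m(A)_+$. Put $b_\e=a(\e-a)_+$. This element is orthogonal to $(a-\e)_+$, so that
\[
d_\tau(b_\e)\leq d_\tau(a)-d_\tau((a-\e)_+)\longrightarrow0\qquad(\e\to0)
\]
for each $\tau$. The convergence is uniform, because $\QT(A)$ is the convex hull of a finite set. Theorem \ref{thm:small} now gives $d(b_\e)\to0$. Since $a\sim(a-\e/2)_++b_\e$, we have $d(a)\leq d((a-\e/2)_+)+d(b_\e)$, and $d$ is lower semicontinuous.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comparison in algebras of finite stable rank}\label{sec:sr}

Our aim here is to turn an inequality between ranks into an inequality in $\WA$, at the cost of an error of small rank and a fixed multiple of the unit. We begin near a single quasitrace, where no assumption on the stable rank is needed.

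\begin{lms}\label{lem:local}
Let $b\in\M_l(A)_+$ and $m\geq1$ satisfy $\hat{b}\geq m$. Given $\tau\in\QT(A)$ and $\delta>0$, there is a contraction $w\in\overline{b\M_{l,m}(A)}$ such that $d_\sigma(1_m-w^*w)<\delta$ for all $\sigma$ in a neighbourhood of $\tau$.
\end{lms}

\begin{proof}
If $d_\tau=\lambda_1+\lambda_2$ as functionals, then $\lambda_2$ is finite at $u$. Hence $\lambda_2(\cl{b})\geq m\lambda_2(u)$, and so $\lambda_1(mu)+\lambda_2(\cl{b})\geq m$. By Theorem \ref{thm:edwards} there is $c_0\in(A\otimes\mathcal{K})_+$ with $c_0\precsim1_m$, $c_0\precsim b$ and $d_\tau(c_0)>m-\delta$.

Each $(c_0-\e)_+$ has the form $r^*1_mr$, and so is equivalent to $1_mrr^*1_m\in\M_m(A)$. Thus there is $c\in\M_m(A)_+$ with $c\precsim b$ and $d_\tau(c)>m-\delta$. Choose $\e>0$ with $d_\tau((c-2\e)_+)>m-\delta$, and write $(c-\e)_+=s^*bs$ with $s\in\M_{l,m}(A)$. Put
\[
w=b^{1/2}s\,h((c-\e)_+),\qquad\text{where } h(t)=\max\{t,\e\}^{-1/2}.
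\]
Then $w^*w=\min\{1,\e^{-1}(c-\e)_+\}$. In particular $w$ is a contraction, and $1_m-w^*w$ is orthogonal to $(c-2\e)_+$. Therefore
\[
d_\sigma(1_m-w^*w)\leq m-d_\sigma((c-2\e)_+).
\]
The right hand side is less than $\delta$ on an open set containing $\tau$.
\end{proof}

Finite stable rank allows us to pass from this local statement to a global one. The point is that a matrix in general position does as well as each of finitely many given ones.

\begin{props}\label{prop:generic}
Suppose that $\sr(A)\leq n$. Let $y\in\WA$ and $m\geq1$ satisfy $\hat{y}\geq m$. For every $\delta>0$ there is $c\in\M_m(A)_+$ with $\|\hat{c}\|\leq\delta$ and
\[
mu\leq y+(n-1)u+\cl{c}.
\]
\end{props}

\begin{proof}
Write $y=\cl{b}$ with $b\in\M_l(A)_+$. Lemma \ref{lem:local} and compactness give contractions $w_1,\ldots,w_p\in\overline{b\M_{l,m}(A)}$ such that the elements $k_i:=1_m-w_i^*w_i$ satisfy
\[
\min_i d_\sigma(k_i)<\delta\qquad\text{for every }\sigma\in\QT(A).
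\]
Consider the space
\[
\Omega:=\left\{\varphi=\begin{pmatrix}\varphi_1\\ \varphi_2\end{pmatrix}\ \Big|\ \varphi_1\in\overline{b\M_{l,m}(A)},\ \varphi_2\in\M_{n-1,m}(A)\right\},
\]
the second block being absent if $n=1$. Every $\varphi\in\Omega$ satisfies $\cl{\varphi}\leq y+(n-1)u$. The sets
\[
U_i:=\{\varphi\in\Omega\mid 1_m\precsim\varphi^*\varphi\oplus k_i\}
\]
are open, and we claim that they are dense in $\Omega$.

Let $\varphi\in\Omega$. By Lemma \ref{lem:leftinv} there are arbitrarily small $\eta_1\in\M_m(A)$ and $\eta_2\in\M_{n-1,m}(A)$ for which
\[
\psi:=\begin{pmatrix}w_i^*\varphi_1+\eta_1\\ \varphi_2+\eta_2\end{pmatrix}
\]
is left invertible. The matrix
\[
\varphi':=\begin{pmatrix}\varphi_1+w_i\eta_1\\ \varphi_2+\eta_2\end{pmatrix}
\]
belongs to $\Omega$, is close to $\varphi$, and satisfies
\[
\psi=\begin{pmatrix}w_i^*&0\\0&1_{n-1}\end{pmatrix}\varphi'+\begin{pmatrix}k_i\eta_1\\0\end{pmatrix}.
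\]
Thus $mu=\cl{\psi}\leq\cl{\varphi'}+\cl{k_i}$. So $\varphi'\in U_i$, proving the claim.

Pick $\varphi\in U_1\cap\cdots\cap U_p$. For some $\e>0$ we still have $1_m\precsim(\varphi^*\varphi-\e)_+\oplus k_i$ for all $i$. Put $c=(\e-\varphi^*\varphi)_+$. Since $c$ is orthogonal to $(\varphi^*\varphi-\e)_+$,
\[
d_\sigma(c)\leq m-d_\sigma((\varphi^*\varphi-\e)_+)\leq\min_i d_\sigma(k_i)<\delta
\]
for every $\sigma$. Since $\varphi^*\varphi+c$ is invertible, $mu\leq\cl{\varphi}+\cl{c}\leq y+(n-1)u+\cl{c}$.
\end{proof}

\begin{thms}\label{thm:approx}
Suppose that $\sr(A)\leq n$. Let $x,y\in\WA$ satisfy $\hat{x}\leq\hat{y}$, and let $x=\cl{a}$ with $a\in\M_m(A)_+$. For every $\delta>0$ there is $c\in\M_m(A)_+$ with $\|\hat{c}\|\leq\delta$ and
\[
x+mu\leq y+\cl{c}+(m+n-1)u.
\]
\end{thms}

\begin{proof}
For $j\geq1$ put $a_j=(1/j-a)_+\in\M_m(A)$. As $a+a_j$ is invertible, we have $\hat{y}+\hat{a}_j\geq\hat{x}+\hat{a}_j\geq m$. Proposition \ref{prop:generic} provides $c_j\in\M_m(A)_+$, which we scale to be contractions, with $\|\hat{c}_j\|\leq2^{-j}\delta$ and
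\[
mu\leq y+\cl{a_j}+(n-1)u+\cl{c_j}.
\]
Put $c=\sum_j2^{-j}c_j$. By (\ref{eq:series}), $\|\hat{c}\|\leq\delta$ and $\cl{c_j}\leq\cl{c}$. Orthogonality gives $\cl{(a-1/j)_+}+\cl{a_j}\leq mu$. Adding $\cl{(a-1/j)_+}$ to the displayed inequality, we obtain
\[
\cl{(a-1/j)_+}+mu\leq y+\cl{c}+(m+n-1)u.
\]
This holds for every $j$, and Proposition \ref{basics} (i) completes the proof.
\end{proof}

It remains to remove $mu$. The next lemma is an analogue for $\WA$ of the classical cancellation theorems for projective modules. For stable rank one it is due to R{\o}rdam and Winter (\cite{RW}). What matters is that the loss does not depend on $m$.

\begin{lms}\label{lem:cancel}
Suppose that $\sr(A)\leq n$. If $x,y\in\WA$ and $x+(m+n-1)u\leq y+mu$ for some $m\geq1$, then $x\leq y$.
\end{lms}

\begin{proof}
Write $x=\cl{a}$, $y=\cl{b}$ and $k=m+n-1$. Fix $0<\e<1$, and put $a_\e=(a-\e)_+$ and $e=((a\oplus1_k)-\e/2)_+$. There is $r$ with $e=r^*(b\oplus1_m)r$. With $h(t)=\max\{t,\e/2\}^{-1/2}$, set
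\[
v:=(b\oplus1_m)^{1/2}\,r\,h(e)=\begin{pmatrix}v_{11}&v_{12}\\v_{21}&v_{22}\end{pmatrix},\qquad v_{22}\in\M_{m,k}(A).
\]
Then $v^*v=\min\{1,2e/\e\}$ acts as a unit on $a_\e\oplus1_k$.

By Lemma \ref{lem:leftinv} there is $v_{22}'$ with a right inverse $\rho$ and with $\|v_{22}-v_{22}'\|\leq1/2$. Let $v'$ be the result of replacing $v_{22}$ by $v_{22}'$ in $v$, and put
\[
\xi:=\begin{pmatrix}a_\e\\-\rho v_{21}a_\e\end{pmatrix}.
\]
The lower block of $v'\xi$ is zero, and its upper block is a right multiple of $b^{1/2}$. Hence $\cl{v'\xi}\leq y$. On the other hand $v^*v\xi=\xi$, so
\[
\xi^*\xi=(v\xi)^*(v\xi)\leq2(v'\xi)^*(v'\xi)+2\|v-v'\|^2\xi^*\xi\leq2(v'\xi)^*(v'\xi)+\tfrac12\xi^*\xi.
\]
Thus $a_\e^2\leq\xi^*\xi\leq4(v'\xi)^*(v'\xi)$, and $\cl{a_\e}\leq y$. As $\e$ was arbitrary, $x\leq y$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The density conjecture}\label{sec:density}

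We now prove Theorems A and B. The first proposition is elementary and may be known to experts. For commutative algebras, compare \cite{Ph}.

\begin{props}\label{prop:srrc}
If $k$ is an integer with $k>\rc(A)+2$, then $\sr(A)\leq k$.
\end{props}

\begin{proof}
Let $a\in\M_{k,1}(A)$ and $\e>0$, and put $b=(\e^2-aa^*)_+\in\M_k(A)$. Since $b+aa^*$ is invertible and $\cl{aa^*}\leq u$, we have $\hat{b}\geq k-1$. Hence $u\leq\cl{b}$, and there is a column $w=b^{1/2}r$ with $w^*w=1$.

Let $f(t)=0$ for $t\leq\e^2$ and $f(t)=1-\e t^{-1/2}$ for $t\geq\e^2$. The column $a'=f(aa^*)a$ satisfies $\|a-a'\|\leq\e$ and $w^*a'=0$. So $w^*(a'+\e w)=\e1$, and $a'+\e w$ is a left invertible column within $2\e$ of $a$.
\end{proof}

\begin{thms}\label{thm:main}
The following are equivalent:
\begin{enumerate}
\item[(i)] $\rc(A)<\infty$;
\item[(ii)] $\sr(A)<\infty$ and $\LDF(A)$ is dense in $\DF(A)$;
\item[(iii)] $\sr(A)<\infty$ and $A$ has property (SB).
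\end{enumerate}
If (SB) holds with constants $\delta$ and $N$, then $\rc(A)\leq N+2\,\sr(A)-2$.
\end{thms}

\begin{proof}
Assume (i). The stable rank is finite by Proposition \ref{prop:srrc}. Density is De Silva's theorem (\cite[Theorem 3.3]{DS}), whose proof is short. Fix an integer $R>\rc(A)$. If $\hat{x}\leq\hat{y}$, then $kx\leq ky+Ru$ for all $k$, whence $d(x)\leq d(y)$ for all $d\in\DF(A)$. Lemma \ref{lem:HB} now gives (ii).

That (ii) implies (iii) is part of Theorem \ref{thm:small}.

Assume (iii), and put $n=\sr(A)$ and $R=N+2n-2$. Suppose that $\hat{x}+R\leq\hat{y}$. Apply Theorem \ref{thm:approx} to $x+Ru$ and $y$, with the constant $\delta$ of (SB). The resulting element $c$ satisfies $\cl{c}\leq Nu$, so for some $m$ we have
\[
x+(R+m)u\leq y+(N+m+n-1)u.
\]
With $M=N+m+n-1$ this reads $x+(M+n-1)u\leq y+Mu$. By Lemma \ref{lem:cancel}, $x\leq y$. Thus $\rc(A)\leq R$.
\end{proof}

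Theorem A is the equivalence of (i) and (ii).

\begin{proof}[Proof of Theorem B]
If $d\in\overline{\LDF(A)}$, then $d(x)\leq\|\hat{x}\|$ for all $x$, so $d$ is absolutely continuous. Conversely, let $d$ be absolutely continuous, put $n=\sr(A)$, and suppose that $\hat{x}\leq\hat{y}$. Apply $d$ to the inequality of Theorem \ref{thm:approx} and let $\delta\to0$. This yields $d(x)\leq d(y)+n-1$. The same argument applies to $kx$ and $ky$ for every $k$, and therefore $d(x)\leq d(y)$. By Lemma \ref{lem:HB}, $d\in\overline{\LDF(A)}$.

If $d=td_1+(1-t)d_2$ is absolutely continuous and $0<t<1$, then so are $d_1\leq d/t$ and $d_2\leq d/(1-t)$. Thus $\overline{\LDF(A)}$ is a face. If $\rc(A)=\infty$, then (SB) fails by Theorem \ref{thm:main}, and the remaining assertions follow from Theorem \ref{thm:small}.
\end{proof}

For crossed products the criterion has a dynamical form. The next corollary depends on the recent preprint \cite{OAI} (see also \cite{EN}), and is not used in the sequel.

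\begin{cors}
Let $h$ be a minimal homeomorphism of an infinite compact metrizable space $X$. Then $\mathrm{C}(X)\rtimes_h\mathbb{Z}$ satisfies the density conjecture if and only if $(X,h)$ has finite mean dimension.
\end{cors}

\begin{proof}
The crossed product has stable rank one by \cite{AL}. By \cite{OAI} its radius of comparison is half the mean dimension, the value $\infty$ included. Apply Theorem A.
\end{proof}

\begin{rems}\label{rem:limits} {\rm
Property (SB) is necessary for density in general, and it is sufficient if $\sr(A)<\infty$ or if $\QT(A)$ has finitely many extreme points. It is not sufficient in general. Indeed, in a $2$-subhomogeneous algebra every nonzero $x$ has $\|\hat{x}\|\geq1/2$, so Ma's counterexample has (SB) for trivial reasons. This also shows that the description of $\overline{\LDF(A)}$ in Theorem B can fail in infinite stable rank. We do not know whether (SB) implies density for all simple unital C$^*$-algebras.}
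\end{rems}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Simple examples}\label{sec:examples}

This section contains the proof of Theorem C. We identify projections over commutative algebras with vector bundles, and write $\theta^t$ for the trivial bundle of rank $t$. We use repeatedly that a subequivalence between projections in an inductive limit already holds at some finite stage. All three examples rest on Villadsen's Chern class obstruction.

\begin{lms}\label{lem:chern}
Let $Z=\prod_\lambda\CP^{j(\lambda)}$ be a finite or countable product, and let $L_\lambda$ be the pullback of the tautological line bundle on the factor $\lambda$. Let $F=\bigoplus_\lambda L_\lambda^{\oplus s_\lambda}$ be a finite sum with $s_\lambda\leq j(\lambda)$. If $[F\oplus\theta^t]=[G\oplus\theta^{t'}]$ in $\mathrm{K}^0(Z)$ for a vector bundle $G$, then $t'\leq t$.
\end{lms}

\begin{proof}
By fixing the coordinates not occurring in $F$, we may assume that the product is finite. The top Chern class of $F$ is $\prod_\lambda c_1(L_\lambda)^{s_\lambda}$, which is nonzero by the K\"unneth formula. Since $F$ and $G$ have the same Chern classes, $\rank(G)\geq\rank(F)$. Hence $t'\leq t$.
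\end{proof}

\subsection*{An example of stable rank one}

By Theorem B, any simple unital AH algebra of stable rank one and infinite radius of comparison will serve as $A_1$. Algebras of this kind are well known; we give a construction for completeness.

\begin{proof}[Proof of Theorem C (i)]
Put $r_1=1$ and $X_1=\CP^1$, and define
\[
r_{n+1}=(2^n+1)r_n,\qquad X_{n+1}=X_n^{2^n}\times\CP^{(n+1)r_{n+1}}.
\]
Let $B_n=\M_{r_n}(\mathrm{C}(X_n))$, and map $B_n$ to $B_{n+1}$ by
\[
f\mapsto\mathrm{diag}(f\circ\gamma_1,\ldots,f\circ\gamma_{2^n},f(x_n)),
\]
where $\gamma_i\colon X_{n+1}\to X_n$ are the coordinate projections and $x_n\in X_n$. As the $\gamma_i$ are onto, we can choose the points so that, for each $n$, the images of the $x_m$ ($m\geq n$) under iterated coordinate projections are dense in $X_n$. Every nonzero element of $B_n$ then becomes full at a later stage, so the limit $A_1$ is simple. A simple unital limit of such algebras along diagonal maps has stable rank one (\cite{EHT}).

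Fix $n\geq3$. Let $y$ be the class of $nr_n$ copies of the tautological bundle on the last factor $\CP^{nr_n}$ of $X_n$, so that $\hat{y}=n$. The image of this bundle at stage $m>n$ is $F\oplus\theta^t$, where $F$ is as in Lemma \ref{lem:chern} and
\[
t=nr_m\Big(1-\prod_{i=n}^{m-1}\frac{2^i}{2^i+1}\Big)\leq n2^{1-n}r_m<r_m.
\]
By that lemma it does not contain $\theta^{r_m}$, the unit of $B_m$. Thus $u\not\leq y$ in $\mathrm{W}(A_1)$, and $\rc(A_1)\geq n-1$. So $\rc(A_1)=\infty$, and Theorem B applies.
\end{proof}

\subsection*{A construction with unique trace}

The other two examples come from a common scheme, modelled on \cite{V2}. Let $D$ be a separable, unital, nuclear and residually finite-dimensional C$^*$-algebra. We define projections $p_n\in\M_\infty(D)$ and corners $E_n=p_n\M_\infty(D)p_n$ recursively, beginning with $p_0=1_D$. Given $p_{n-1}$, we choose first a unital $*$-homomorphism $\pi_n\colon E_{n-1}\to\M_{r_n}$, and then a full projection $t_n\in\M_\infty(D)$. We put
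\[
p_n=p_{n-1}\oplus(1_{r_n}\otimes t_n),\qquad\phi_n\colon E_{n-1}\to E_n,\quad\phi_n(a)=a\oplus(\pi_n(a)\otimes t_n).
\]
The maps $\phi_n$ are unital and injective, and we regard each $E_n$ as a subalgebra of the limit $A$. Let $e_n=p_{n-1}\oplus0\in E_n$ and $f_n=1-e_n$. We impose two conditions:
\begin{enumerate}
\item[(a)] for every $n$ and every nonzero $a\in E_n$ there is $m>n$ with $\pi_m(a)\neq0$;
\item[(b)] $\tau(e_n)\leq2^{-n}$ for every tracial state $\tau$ on $E_n$.
\end{enumerate}
Condition (a) can always be arranged. Fix a dense sequence in each $E_n$ as it is constructed. Using residual finite-dimensionality, choose $\pi_m$ so that $\|\pi_m(a)\|\geq\|a\|/2$ for the first $m$ terms of the sequences for $E_0,\ldots,E_{m-1}$. This requirement is unaffected if $\pi_m$ is replaced by a multiple of itself.

\begin{lms}\label{lem:scheme}
If (a) and (b) hold, then $A$ is simple, separable, unital, nuclear and stably finite, and $\QT(A)$ consists of a single trace. For $m\geq n\geq1$, the projection $f_n^{\oplus n}\in\M_n(E_m)$ is equivalent in $\M_\infty(D)$ to
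\begin{equation}\label{eq:fn}
\bigoplus_{i=n}^m t_i^{\oplus s_i},\qquad\text{for some } s_i\leq ir_i.
\end{equation}
\end{lms}

\begin{proof}
Only simplicity, the assertions on traces, and (\ref{eq:fn}) need comment. A nonzero closed ideal of $A$ contains a nonzero element $a$ of some $E_n$. If $\pi_m(a)\neq0$, then the ideal of $E_m$ generated by $a$ contains a copy of the full projection $t_m$. So $A$ is simple.

Each $E_n$ has a tracial state, hence so does $A$, which is therefore stably finite. Let $\tau$ be a tracial state on $A$, let $b\in E_{n-1}$ be a positive contraction, and let $\mathrm{tr}$ be the normalised trace on $\M_{r_n}$. Then
\[
\tau(b)=\tau(e_nb)+(1-\tau(e_n))\,\mathrm{tr}(\pi_n(b)),
\]
so $|\tau(b)-\mathrm{tr}(\pi_n(b))|\leq2^{-n}$. For fixed $b$ we may let $n\to\infty$, and it follows that $\tau$ is unique. Since $A$ is nuclear, it has no other normalised quasitraces.

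Finally, $f_n^{\oplus n}$ is $t_n^{\oplus nr_n}$ at stage $n$. For a projection $q\in\M_n(E_{i-1})$, the image $\phi_i(q)$ is equivalent to $q\oplus t_i^{\oplus s}$ with $s=\rank(\pi_i(q))\leq nr_i$. This gives (\ref{eq:fn}) by induction.
\end{proof}

\begin{proof}[Proof of Theorem C (ii)]
Take $D=\mathrm{C}(Z)$ with $Z=\prod_{j\geq1}\CP^j$. Choose $\pi_n$ as above, with $r_n\geq2^n\rank(p_{n-1})$. Then let $t_n=L_{j_n}$, where $j_n\geq nr_n$ and $j_n>j_{n-1}$. The space $Z$ is connected, so (b) holds by a comparison of ranks. The limit $A_2$ is a simple AH algebra with exactly one lower semicontinuous dimension function.

Put $x_n=(n+1)\cl{e_n}$, so that $\|\hat{x}_n\|\leq(n+1)2^{-n}\to0$. Suppose that $x_n\leq nu$. At some stage $m\geq n$ we then have an isomorphism of bundles
\[
e^{\oplus(n+1)}\oplus G\cong e^{\oplus n}\oplus F,
\]
where $e$ is the image of $e_n$ and $F$ is the bundle (\ref{eq:fn}). Thus $[F]=[e\oplus G]$ in $\mathrm{K}^0(Z)$. But $e$ contains $p_0=\theta^1$, while $F$ is as in Lemma \ref{lem:chern}. This is a contradiction.

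Hence $x_n\not\leq nu$ for every $n$, and $A_2$ does not have property (SB). By Theorem \ref{thm:small} it has a singular dimension function.
\end{proof}

\subsection*{An example with a unique dimension function}

The argument just given works because the Chern class obstruction survives cancellation. For $A_3$ we need an obstruction which does not. We obtain one from finite binary trees, whose leaves carry half of the mass but lie arbitrarily far from the root.

Let $V$ be the set of finite words in $\{0,1\}$, viewed as a tree rooted at the empty word. For $N\geq1$, let $V_N$ be the subtree of words of length at most $N$. Put
\[
Z=\prod_{j\geq1}\prod_{v\in V}\CP^j,
\]
with line bundles $L_{j,v}$. Consider the C$^*$-algebra $\prod_N\M_{V_N}(\mathrm{C}(Z))$ of bounded sequences of matrices indexed by the sets $V_N$. An element has {\it propagation at most $R$} if, for every $N$, its $(v,w)$ entry vanishes whenever $\mathrm{dist}(v,w)>R$. Let $\mathcal{R}$ be the closure of the $*$-algebra of elements of finite propagation. We single out some elements.
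\begin{enumerate}
\item[(1)] Let $\ell\in\mathcal{R}$ be the diagonal projection whose $N$th component is the indicator of the words of length $N$.
\item[(2)] For $i=0,1$, let $S_i\in\mathcal{R}$ be the partial isometry whose $N$th component sends the basis vector $\delta_v$ to $\delta_{vi}$ if $v$ has length less than $N$, and to zero otherwise.
\item[(3)] For $j\geq1$, let $g_j\in\M_{j+1}(\mathcal{R})$ be the projection of propagation zero whose value at $v\in V_N$ is the rank one projection in $\M_{j+1}(\mathrm{C}(Z))$ onto $L_{j,v}$.
\end{enumerate}

\begin{lms}\label{lem:D}
There is a separable, nuclear and residually finite-dimensional C$^*$-subalgebra $D\subseteq\mathcal{R}$ which contains $1$, $\ell$, $S_0$, $S_1$ and the entries of every $g_j$. Each $g_j$ is full in $\M_{j+1}(D)$, and for all $k\geq1$,
\begin{equation}\label{eq:paradox}
k\cl{1_D}\leq\cl{1_D}+2(k-1)\cl{\ell}\qquad\text{in }\mathrm{W}(D).
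\end{equation}
\end{lms}

\begin{proof}
Nuclearity is obtained as for uniform Roe algebras of spaces of finite asymptotic dimension (cf.\ \cite{WZ}). For $0\leq h<k$, delete from each $V_N$ the edges joining a word of length congruent to $h$ modulo $k$ to its children. The resulting components have fewer than $2^k$ vertices. Compression to the corresponding diagonal blocks is a conditional expectation $\Phi_{k,h}$ from $\mathcal{R}$ onto a subhomogeneous subalgebra.

Each edge is deleted for exactly one $h$. Hence, if $\mathrm{dist}(v,w)\leq R$, the map $\Psi_k:=\frac1k\sum_h\Phi_{k,h}$ multiplies the $(v,w)$ entry by a number in $[1-R/k,1]$. The norm of an element of propagation at most $R$ is bounded by the supremum of the norms of its entries, times the largest cardinality of a ball of radius $R$ in $V$. It follows that $\Psi_k(a)\to a$ for $a$ of finite propagation, and so for all $a\in\mathcal{R}$.

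Let $D$ be the smallest C$^*$-subalgebra of $\mathcal{R}$ which contains the listed elements and is invariant under the countably many maps $\Phi_{k,h}$. It is separable, and evaluations at pairs $(N,z)$ show that it is residually finite-dimensional. Each $\Phi_{k,h}(D)=D\cap\Phi_{k,h}(\mathcal{R})$ is a subhomogeneous C$^*$-algebra. The unital completely positive map $\Psi_k|_D$ thus factors through the nuclear algebra $\bigoplus_h\Phi_{k,h}(D)$, and $D$ is nuclear.

The $j+1$ diagonal entries of $g_j\in\M_{j+1}(D)$ sum to $1_D$, so $g_j$ is full. The partial isometries $S_0$ and $S_1$ have orthogonal ranges and common source $1-\ell$. Therefore $2\cl{1_D}\leq\cl{1_D}+2\cl{\ell}$, and (\ref{eq:paradox}) follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem C (iii)]
Apply the construction to the algebra $D$ of Lemma \ref{lem:D}. Having chosen $\pi_n$, take $R_n$ with $p_{n-1}\in\M_{R_n}(D)$ and put
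\[
t_n=g_{j_n}\oplus\ell^{\oplus2^{n+1}R_n},\qquad\text{where } j_n\geq nr_n\text{ and } j_n>j_{n-1}.
\]
This projection is full, and (\ref{eq:paradox}) gives
\[
2^n\cl{p_{n-1}}\leq2^nR_n\cl{1_D}\leq\cl{1_D}+\cl{t_n}\leq\cl{p_n}.
\]
Since $E_n$ is a corner of a matrix algebra over $D$, this means that
\begin{equation}\label{eq:en}
2^n\cl{e_n}\leq u\qquad\text{in }\mathrm{W}(E_n).
\end{equation}
In particular (b) holds, and Lemma \ref{lem:scheme} applies to the limit $A_3$. Let $\tau$ be its trace, and note that $\tau(f_n)\geq1/2$.

We first verify property (SB). Let $a\in\M_k(A_3)_+$ satisfy $d_\tau(a)\leq1/2$, and let $\e>0$. Choose $n$ with $2^n\geq k$ and $b_0\in\M_k(E_{n-1})_+$ with $\|a-b_0\|<\e/2$. Then $b=(b_0-\e/2)_+$ satisfies $(a-\e)_+\precsim b\precsim a$. In $\M_k(E_n)$, the element $b$ is the orthogonal sum of an element of $\M_k(e_nE_ne_n)$ and of $\pi_n(b)\otimes t_n$. The class of the first summand is at most $k\cl{e_n}\leq u$, by (\ref{eq:en}). The second is Cuntz equivalent to $t_n^{\oplus s}$, where $s=\rank(\pi_n(b))$. We have
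\[
\frac{s}{2r_n}\leq\frac{s}{r_n}\,\tau(f_n)\leq d_\tau(b)\leq\frac12,
\]
so $s\leq r_n$, and the class of the second summand is at most $\cl{f_n}\leq u$. Thus $\cl{(a-\e)_+}\leq2u$ for all $\e$, and $\cl{a}\leq2u$. By Corollary \ref{cor:finite}, $\DF(A_3)=\{d_\tau\}$.

Next we show that $u\not\leq n\cl{f_n}$ for every $n$. Suppose otherwise. Since $1_D\precsim p_m$ for all $m$, (\ref{eq:fn}) provides $m\geq n$ and $K$ such that
\[
1_D\precsim P:=\Big(\bigoplus_{i=n}^m g_{j_i}^{\oplus j_i}\Big)\oplus\ell^{\oplus K}.
\]
So there is a column $w$ over $D$ with $w^*w=1$ and $Pw=w$. Choose a column $w'$ over $\mathcal{R}$ whose entries have propagation at most some $R$, and with $\|w-w'\|<1$. As $P$ has propagation zero, we may replace $w'$ by $Pw'$.

Fix $N>R$, and let $\xi(z)$ be the image of the root vector $\delta_\emptyset$ under the $N$th component of $w'$ at $z\in Z$. This vector is nonzero, because the corresponding component of $w$ is an isometry. It lies in the range of $P$, and is supported on words of length at most $R<N$. Its components in the summands $\ell$ therefore vanish. Thus $\xi$ is a nowhere vanishing section of
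\[
\bigoplus_{i=n}^m\bigoplus_{v\in V_N}L_{j_i,v}^{\oplus j_i},
\]
which contradicts Lemma \ref{lem:chern}.

Since $d_\tau(n\cl{f_n})\geq n/2$, we conclude that $\rc(A_3)=\infty$. As $\LDF(A_3)=\DF(A_3)$, Theorem A gives $\sr(A_3)=\infty$.
\end{proof}

\end{document}
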